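\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A Faber--Krahn inequality for surface Stokes flow]
{A Faber--Krahn inequality for the surface Stokes operator under an upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp lower bound for the first eigenvalue of the no-slip Stokes
operator on a simply connected surface with Gauss curvature at most $\kappa\ge0$
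and area at most $2\pi/\kappa$. Among open subsets of given area and arbitrary
topology, the geodesic disk of constant curvature $\kappa$ is the minimizer,
and relatively compact minimizers are such disks up to null sets. On surfaces of
nonpositive curvature there is no restriction on the area. The result follows
from a sharp Poincar\'e inequality for the Hessian, valid in every dimension,
whose only geometric hypothesis is an isoperimetric inequality. Its proof
compares two rearrangements and needs no estimates of special functions beyond
one monotonicity property.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth Riemannian surface with Gauss curvature $K$, and let
$\Omega\subseteq M$ be an open set of finite area. The eigenvalue problem for the
surface Stokes operator asks for a tangent velocity field $U\ne0$, a pressure
$\varpi$ and a number $\mu$ with
\begin{equation}\label{eq:stokes}
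-2\dv E(U)+\nabla\varpi=\mu U,\quad \dv U=0\quad\text{in }\Omega,
\qquad U=0\quad\text{on }\partial\Omega,
\end{equation}
where $E(U)=\frac12(\nabla U+\nabla U^{\intercal})$ is the deformation tensor.
This viscous term is the one used for fluid films and membranes
\cite{Scriven,JOR}. The lowest eigenvalue $\mu_1(\Omega)$ gives the best constant
in the Poincar\'e--Korn inequality for incompressible fields. By the energy
identity, an unforced Navier--Stokes flow of viscosity $\nu$ in $\Omega$ decays in
$L^2$ at least as fast as $e^{-\nu\mu_1(\Omega)t}$. The Faber--Krahn problem is to
find the least value of $\mu_1(\Omega)$ for a given area.

For the Laplace--Beltrami operator the answer is classical. On a simply
connected surface with $K\le\kappa$, under a restriction on the area if
$\kappa>0$, the first Dirichlet eigenvalue is at least that of the geodesic disk
of the same area and constant curvature $\kappa$; see Bandle \cite{Bandle}. The
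proof is by symmetrization. It does not apply to \eqref{eq:stokes}, because
symmetrization does not respect the constraint $\dv U=0$.

Earlier work on the Stokes problem concerns flat space. Henrot, Mazari-Fouquer and
Privat \cite{HMP} showed that the disk satisfies the first and second order
optimality conditions in $\R^2$, where they expected it to be the minimizer, and
that the ball is not optimal in $\R^3$. On a simply connected plane domain, a
stream function turns \eqref{eq:stokes} into the buckling problem for a clamped
plate, and optimality of the disk is then a conjecture of P\'olya and Szeg\H{o}
\cite{PS}. Szeg\H{o} \cite{Szego} proved it for eigenfunctions of one sign, and
Ashbaugh and Laugesen \cite{AL} proved it up to a constant factor. That conjecture
was settled recently, by Tang and Zhang \cite{TZ} in the plane and by Dai, Sun and
Zhang \cite{DSZ1,DSZ2} in all dimensions. We know of no sharp bound for
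\eqref{eq:stokes} on surfaces of variable curvature.

Here we prove the analogue of Bandle's theorem for \eqref{eq:stokes} and every
$\kappa\ge0$. If $M$ is simply connected and noncompact, $K\le\kappa$ and
$\kappa|M|\le2\pi$, then
\begin{equation}\label{eq:intro}
\mu_1(\Omega)\ge\mu_1(B),
\end{equation}
where $B$ is the geodesic disk of curvature $\kappa$ with $|B|=|\Omega|$
(Theorem~\ref{thm:stokes}). The set $\Omega$ may have any number of holes, its
boundary need not be regular, and $K$ need not be bounded below. In particular,
\[
|\Omega|\,\mu_1(\Omega)\ge\pi j_{1,1}^2
\]
on every Cartan--Hadamard surface, the plane included, and on every simply
connected minimal surface in Euclidean space. Here $j_{\alpha,1}$ is the first
positive zero of the Bessel function $J_\alpha$.

In terms of the stream function $u$, the dissipation equals
$\int(|\nabla^2u|^2-K|\nabla u|^2)$, so an upper bound on $K$ has the favorable
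sign. The main step is a sharp lower bound for
$\int|\nabla^2u|^2/\int|\nabla u|^2$ in terms of the measure of
$\{\nabla u\ne0\}$ (Theorem~\ref{thm:hess}). This bound uses only an isoperimetric
inequality, it holds in every dimension, and it allows $u$ to take different
constant values on the holes of $\Omega$. The method has limits. It does not give
the sharp comparison with hyperbolic disks when $K\le\kappa<0$, where we obtain
only the comparison with flat disks. Nor does it treat spherical caps larger than
a hemisphere.

The works closest to ours are \cite{TZ,DSZ1,DSZ2} and Mortazavi's paper
\cite{Mortazavi} on loaded plates. The idea of symmetrizing a function of $u$ and
$|\nabla u|$, after adding a divergence to the energy, is due to Tang and Zhang.
Weights that depend on the volume of a superlevel set go back to Bossel and Daners
\cite{Bossel,Daners}, and are used for plates in \cite{DSZ2,Mortazavi}. A function
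of the form $|\nabla u|^2+2G(u)$, with a fixed power $G$, is symmetrized in
\cite[Section~4]{Mortazavi}. In these papers the transformation is built from the
solutions on Euclidean balls, and most of the work lies in verifying a pointwise
inequality. We instead build $G$ from the distribution function of $u$ itself, and
replace that verification by two applications of the Hardy--Littlewood inequality.

Section~\ref{sec:prelim} fixes the notation and records the integration-by-parts
identities. Section~\ref{sec:rearr} introduces the rearrangements and the radial
weights. The Hessian inequality is proved in Section~\ref{sec:hess}, and
\eqref{eq:intro} with its equality case in Section~\ref{sec:stokes}.
Section~\ref{sec:examples} has two examples concerning the hypotheses. Two
auxiliary lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a smooth, connected, noncompact Riemannian manifold without
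boundary, of dimension $n\ge2$. It need not be complete. We write $|S|$ and
$\Per(S)$ for the volume and the perimeter of $S\subset M$, and $|\cdot|$ for the
Frobenius norm of a tensor. The subscript $c$ on a Sobolev space indicates compact
support in $M$. We often use the fact that the derivative of a Sobolev function
or vector field vanishes almost everywhere on its zero set.

Fix $\kappa\ge0$. For $\kappa>0$ put $s(r)=\kappa^{-1/2}\sin(\sqrt\kappa\,r)$ and
$R_\kappa=\pi/(2\sqrt\kappa)$. For $\kappa=0$ put $s(r)=r$ and $R_\kappa=\infty$.
Set
\[
\tau=\frac{s}{s'},\qquad I(r)=|\mathbb S^{n-1}|\,s(r)^{n-1},\qquad
V(r)=\int_0^rI .
\]
Thus $I(r)$ and $V(r)$ are the perimeter and the volume of a geodesic ball of
radius $r$ in the space form of curvature $\kappa$. Both increase strictly up to
$R_\kappa$. For a $C^1$ function $X(r)$ with $X(0)=0$ let
\[
\D X=\frac{(IX)'}{I}=X'+(n-1)\frac X\tau
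\]
be the divergence of the corresponding radial field. Since
$\tau'=1+\kappa\tau^2$,
\begin{equation}\label{eq:Dtau}
\D\tau=n+\kappa\tau^2 .
\end{equation}

\begin{definition}
We say that $M$ has \emph{property} $(\mathrm I_\kappa)$ if $|M|\le V(R_\kappa)$
and every relatively compact set $S\subset M$ of finite perimeter satisfies
\begin{equation}\label{eq:iso}
\Per(S)\ge I(r),\qquad\text{where }V(r)=|S|.
\end{equation}
\end{definition}

For $n=2$ the condition $|M|\le V(R_\kappa)$ reads $\kappa|M|\le2\pi$, and it is
void when $\kappa=0$. The next lemma is a form of Bol's inequality; see
Appendix~\ref{app:bol}.

\begin{lemma}\label{lem:bol}
Let $M$ be a simply connected surface with $K\le\kappa$ and $\kappa|M|\le2\pi$.
Then $M$ has property $(\mathrm I_\kappa)$. A set of positive area with equality
in \eqref{eq:iso} agrees, up to a null set, with a domain isometric to a geodesic
disk of constant curvature $\kappa$.
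\end{lemma}

\subsection{Stream functions and integration by parts}
On an oriented surface, let $J$ be the rotation of each tangent plane through a
right angle. The identity \eqref{eq:energy} below combines the two formulas for
the surface biharmonic operator in \cite[Lemmas~2.7 and~2.8]{NW}. We include an
intrinsic proof.

\begin{lemma}\label{lem:stream}
Let $M$ be a simply connected surface and let $U\in H^1_c(M)$ be a
divergence-free vector field. Then $U=J\nabla u$ for some $u\in H^2_c(M)$, and
\begin{equation}\label{eq:energy}
2\int_M|E(U)|^2=\int_M\big(|\nabla^2u|^2-K|\nabla u|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
The surface $M$ is diffeomorphic to $\R^2$, and the one-form dual to $JU$ is
closed. Hence $U=J\nabla u$ with $u\in H^2_{\rm loc}(M)$. The function $u$ is
constant outside a large coordinate disk, and we subtract that constant.

Since $J$ is parallel, $\nabla U=J\nabla^2u=JA_0+\frac12(\Delta u)J$, where $A_0$
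is the trace-free part of $\nabla^2u$. The first summand is symmetric and the
second is skew. Therefore $2|E(U)|^2=2|A_0|^2=2|\nabla^2u|^2-(\Delta u)^2$. Now
use Bochner's formula
$\int(\Delta u)^2=\int(|\nabla^2u|^2+K|\nabla u|^2)$.
\end{proof}

The second identity holds in any dimension and contains no curvature. For
$u\in H^2_c(M)$ we write
\[
\Omega_u=\{x\in M:\nabla u(x)\ne0\}.
\]

\begin{lemma}\label{lem:shift}
Let $u\in H^2_c(M)$, and let $g\in C^1(\R)$ have bounded derivative and $g(0)=0$.
Put $G(t)=\int_0^tg$ and
\[
A=\nabla^2u+g(u)\,\mathrm{Id},\qquad \Psi=|\nabla u|^2+2G(u).
\]
Then $\Psi\in W^{1,1}_c(M)$, $\nabla\Psi=2A\nabla u$, and
\begin{equation}\label{eq:shift}
\int_M|\nabla^2u|^2=\int_{\Omega_u}\big(|A|^2+2g'(u)|\nabla u|^2-n\,g(u)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
The statements about $\Psi$ follow from the chain rule, as $|g(u)|\le C|u|$. We
have $|A|^2=|\nabla^2u|^2+2g(u)\Delta u+ng(u)^2$, and $\nabla^2u=0$ almost
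everywhere outside $\Omega_u$. It remains to integrate over $\Omega_u$ and use
$\int_Mg(u)\Delta u=-\int_Mg'(u)|\nabla u|^2$.
\end{proof}

\section{Rearrangements and Radial Weights}\label{sec:rearr}

In this section $M$ has property $(\mathrm I_\kappa)$ and $0\ne u\in H^2_c(M)$ is
fixed. Define $R$ by $V(R)=|\Omega_u|$. Since $M$ is connected and noncompact,
$0<R<R_\kappa$. All rearrangements are taken with respect to the volume
restricted to $\Omega_u$.

\subsection{Radial coordinates}
A \emph{radial coordinate} is a measurable map $\rho:\Omega_u\to[0,R]$ such that
$|\{\rho<r\}|=V(r)$ for $0\le r\le R$. It is \emph{adapted} to an integrable
function $F\ge0$ if $F=F^*\circ\rho$ almost everywhere in $\Omega_u$ for some
nonincreasing $F^*$. Every such $F$ has an adapted radial coordinate. This is
Ryff's theorem \cite{Ryff}, \cite[Chapter~2, Section~7]{BS}: on a finite nonatomic
measure space, a nonnegative measurable function is the composition of its
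decreasing rearrangement with a measure-preserving map. We define $r_F(t)$ by
\[
V(r_F(t))=|\{F>t\}\cap\Omega_u|,\qquad t\ge0 .
\]

\begin{lemma}\label{lem:rearr}
Let $F\ge0$ be integrable and let $\rho$ be adapted to $F$.
\begin{enumerate}
\item[(a)] If $\omega$ is continuous and nonincreasing on $[0,R]$ and $\tilde\rho$
is any radial coordinate, then
\[
\int_{\Omega_u}\omega(\rho)F\ge\int_{\Omega_u}\omega(\tilde\rho)F .
\]
\item[(b)] Let $X\in C^1[0,R]$ with $X(0)=0$. Let $H\in C^1[0,\infty)$ be
nondecreasing, with $H(0)=0$ and $H(F)$ integrable. Then
\[
\int_{\Omega_u}(\D X)(\rho)\,H(F)=\int_0^\infty H'(t)\,(IX)(r_F(t))\,dt .
\]
\item[(c)] Suppose that $F\in W^{1,1}_c(M)$ and that $\nabla F=0$ almost
everywhere outside $\Omega_u$. Then $\rho=r_F(F)$ almost everywhere on
$\{\nabla F\ne0\}$. For every Borel function $\phi\ge0$,
\[
\int_{\Omega_u}\phi(F)|\nabla F|=\int_0^\infty\phi(t)\Per(\{F>t\})\,dt,
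\]
and $\Per(\{F>t\})\ge I(r_F(t))$ for almost every $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $t\ge0$ we have, up to a null set,
\begin{equation}\label{eq:levels}
\{F>t\}\cap\Omega_u=\{\rho<r_F(t)\}.
\end{equation}

Part (a) is the Hardy--Littlewood inequality. The integral of
$\omega(\tilde\rho)$ over any subset of $\Omega_u$ of volume $V(r)$ is at most
$\int_0^r\omega I$. For $r=r_F(t)$, the latter number is the integral of
$\omega(\rho)$ over the set \eqref{eq:levels}. Integration in $t$ gives (a).

For (b), write $H(F)=\int_0^\infty H'(t)\mathbf 1_{\{F>t\}}\,dt$. The integral of
$(\D X)(\rho)$ over the set \eqref{eq:levels} is $(IX)(r_F(t))$.

For (c), note that $r_F(F^*(r))=r$ unless $r$ lies in one of the countably many
nondegenerate intervals on which $F^*$ is constant. The preimage of such an
interval under $\rho$ lies in a level set of $F$, where $\nabla F=0$ almost
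everywhere. This proves the first claim. The second is the coarea formula. The
third follows from \eqref{eq:iso}, because $|\{F>t\}|\ge V(r_F(t))$ and $I$ is
increasing.
\end{proof}

\subsection{The weights}
For $0<L<R_\kappa$ let $\ell(L)$ be the first Dirichlet eigenvalue of a geodesic
ball of radius $L$ in the space form of curvature $\kappa$ and dimension $n+2$.
Its radial eigenfunction $p=p_L$ is smooth and even, and satisfies
\begin{equation}\label{eq:p}
p''+\frac{n+1}{\tau}p'+\ell(L)p=0,\qquad p>0\ \text{ on }[0,L),\qquad p(L)=0 .
\end{equation}
The function $\ell$ is continuous and strictly decreasing. If $\kappa=0$, then
$\ell(L)=j_{n/2,1}^2/L^2$. If $\kappa>0$, the definition extends to $L=R_\kappa$,
where $p=s'$ and $\ell(R_\kappa)=(n+2)\kappa$. In both cases
\begin{equation}\label{eq:ell}
\ell(L)>(n+2)\kappa\qquad\text{for }0<L<R_\kappa .
\end{equation}
On $[0,L)$ we define the smooth functions
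\[
q=-\frac{p'}{p},\qquad h=\frac q\tau .
\]
Equation \eqref{eq:p} becomes $q'=\ell(L)+q^2-(n+1)h$, that is,
\begin{equation}\label{eq:riccati}
\D q-q^2=\ell(L)-2h .
\end{equation}
The only further information that we need about $p$ is the following lemma,
proved in Appendix~\ref{app:mono}.

\begin{lemma}\label{lem:mono}
The functions $h$ and $q$ are increasing on $[0,L)$, with
$h(0)=\ell(L)/(n+2)>0$ and $q(0)=0$.
\end{lemma}

\section{The Hessian Inequality}\label{sec:hess}

We first use the weights of a slightly larger ball, so that they are bounded on
$[0,R]$. We keep one remainder term for the case of equality.

\begin{proposition}\label{prop:main}
Let $M$ have property $(\mathrm I_\kappa)$, let $0\ne u\in H^2_c(M)$ and
$V(R)=|\Omega_u|$, and let $R<L<R_\kappa$. There is a function
$\Psi\in W^{1,1}_c(M)$ with $\Psi\ge|\nabla u|^2$ such that
\begin{equation}\label{eq:main}
\int_M|\nabla^2u|^2\ge\big(\ell(L)+\kappa\big)\int_M|\nabla u|^2+\mathcal E,
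\end{equation}
where
\[
\mathcal E=\int_0^\infty q(r_\Psi(t))\Big(\Per(\{\Psi>t\})-I(r_\Psi(t))\Big)\,dt
\]
has a nonnegative integrand.
\end{proposition}

\begin{proof}
Integrals without limits are taken over $\Omega_u$. The proof has four steps.

\emph{Step (i), choice of $g$.}
Let $\rho$ be adapted to $|u|$, and write $r(t)=r_{|u|}(t)$. Every level set of
$|u|$ meets $\Omega_u$ in a null set. Hence $r$ is continuous and
$|\nabla|u||=|\nabla u|\ne0$ almost everywhere in $\Omega_u$. By
Lemma~\ref{lem:rearr}(c), $\rho=r(|u|)$ almost everywhere in $\Omega_u$. Define
\begin{equation}\label{eq:g}
g(t)=\int_0^t\big(\kappa+h(r(|\xi|))\big)\,d\xi,\qquad t\in\R .
\end{equation}
This function is odd, increasing and $C^1$, with bounded derivative. Let $G$, $A$
and $\Psi$ be as in Lemma~\ref{lem:shift}. Then $G$ is even and increases on
$[0,\infty)$. It follows that $\Psi\ge|\nabla u|^2$ and that $\rho$ is adapted to
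$G(u)$. Identity \eqref{eq:shift} reads
\begin{equation}\label{eq:step1}
\int|\nabla^2u|^2=\int|A|^2+2\int\big(\kappa+h(\rho)\big)|\nabla u|^2-n\int g(u)^2 .
\end{equation}

\emph{Step (ii), the isoperimetric inequality for $\Psi$.}
Let $\sigma$ be a radial coordinate adapted to $\Psi$. Since
$|\nabla\Psi|\le2|A||\nabla u|$, we have
\[
|A|^2\ge q(\sigma)|\nabla\Psi|-q(\sigma)^2|\nabla u|^2 .
\]
The gradient of $\Psi$ vanishes outside $\Omega_u$. Lemma~\ref{lem:rearr}(c),
followed by Lemma~\ref{lem:rearr}(b) with $X=q$ and $H(t)=t$, gives
\[
\int q(\sigma)|\nabla\Psi|=\int_0^\infty(Iq)(r_\Psi(t))\,dt+\mathcal E
=\int(\D q)(\sigma)\,\Psi+\mathcal E,
\]
and shows that the integrand of $\mathcal E$ is nonnegative. Substituting
$|\nabla u|^2=\Psi-2G(u)$ and using \eqref{eq:riccati}, we obtain
\begin{equation}\label{eq:step2}
\int|A|^2\ge\int\big(\ell(L)-2h(\sigma)\big)\Psi+2\int q(\sigma)^2G(u)+\mathcal E .
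\end{equation}

\emph{Step (iii), change of radial coordinate.}
By Lemma~\ref{lem:mono}, the function $\ell(L)-2h$ is decreasing. Since $\sigma$
is adapted to $\Psi$, Lemma~\ref{lem:rearr}(a) yields
\[
\int\big(\ell(L)-2h(\sigma)\big)\Psi\ge\int\big(\ell(L)-2h(\rho)\big)\Psi .
\]
The function $-q^2$ is also decreasing. Since $\rho$ is adapted to $G(u)$, the same
lemma yields
\[
\int q(\sigma)^2G(u)\ge\int q(\rho)^2G(u).
\]
So we may replace $\sigma$ by $\rho$ in both integrals in \eqref{eq:step2}. We then
expand $\Psi$ and use \eqref{eq:riccati} again to get
\[
\int|A|^2\ge\int\big(\ell(L)-2h(\rho)\big)|\nabla u|^2
+2\int(\D q)(\rho)\,G(u)+\mathcal E .
\]
When this is inserted in \eqref{eq:step1}, the terms containing $h$ cancel:
\begin{equation}\label{eq:step3}
\int|\nabla^2u|^2\ge\big(\ell(L)+2\kappa\big)\int|\nabla u|^2+\mathcal R+\mathcal E,
\qquad
\mathcal R:=2\int(\D q)(\rho)\,G(u)-n\int g(u)^2 .
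\end{equation}

\emph{Step (iv), the terms of order zero.}
Apply Lemma~\ref{lem:rearr}(b) to $F=|u|$, first with $(X,H)=(q,G)$ and then with
$(X,H)=(\tau,g^2)$. In view of \eqref{eq:Dtau} this gives
\begin{align*}
2\int(\D q)(\rho)\,G(u)&=2\int_0^\infty g(t)\,(Iq)(r(t))\,dt,\\
\int\big(n+\kappa\tau(\rho)^2\big)g(u)^2&=2\int_0^\infty g(t)g'(t)\,(I\tau)(r(t))\,dt .
\end{align*}
By \eqref{eq:g}, $g'(t)\tau(r(t))=\kappa\tau(r(t))+q(r(t))$. Subtracting the second
identity from the first, we find
\[
\mathcal R=\kappa\int\tau(\rho)^2g(u)^2-2\kappa\int_0^\infty g(t)\,(I\tau)(r(t))\,dt .
\]
In particular $\mathcal R=0$ if $\kappa=0$. In general,
Lemma~\ref{lem:rearr}(c) with $F=|u|$ and $\phi(t)=g(t)\tau(r(t))$ shows that
\[
\int_0^\infty g(t)\,(I\tau)(r(t))\,dt\le\int\tau(\rho)\,|g(u)|\,|\nabla u| .
\]
Because $\kappa\ge0$, we conclude that
\[
\mathcal R\ge\kappa\int\Big(\tau(\rho)^2g(u)^2-2\tau(\rho)|g(u)||\nabla u|\Big)
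\ge-\kappa\int|\nabla u|^2 .
\]
Together with \eqref{eq:step3}, this proves \eqref{eq:main}.
\end{proof}

\begin{theorem}\label{thm:hess}
Let $M$ have property $(\mathrm I_\kappa)$, let $0\ne u\in H^2_c(M)$, and let
$V(R)=|\Omega_u|$. Then
\begin{equation}\label{eq:hess}
\int_M|\nabla^2u|^2\ge\big(\ell(R)+\kappa\big)\int_M|\nabla u|^2 .
\end{equation}
If equality holds, then $\Omega_u$ has finite perimeter and $\Per(\Omega_u)=I(R)$.
The constant is attained on the geodesic ball of radius $R$ in the space form of
curvature $\kappa$.
\end{theorem}

\begin{proof}
Inequality \eqref{eq:hess} follows from \eqref{eq:main} as $L\downarrow R$.

Suppose that equality holds. Let $\Psi_L$, $q_L$ and $\mathcal E_L$ be the objects
of Proposition~\ref{prop:main}. Then $\mathcal E_L\to0$ as $L\downarrow R$. Fix
$r\in(0,R)$ and choose $\delta>0$ with $|\{|\nabla u|^2>\delta\}|\ge V(r)$. Since
$\Psi_L\ge|\nabla u|^2$, we have $r\le r_{\Psi_L}(t)\le R$ for $0<t<\delta$. For
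these $t$, Lemma~\ref{lem:mono} gives
\[
q_L(r_{\Psi_L}(t))\ge\frac{\tau(r)\,\ell(L)}{n+2},
\]
and the right side stays away from zero as $L\downarrow R$. Hence, for any
$\varepsilon>0$, there are $L$ and $t\in(0,\delta)$ such that $S=\{\Psi_L>t\}$
satisfies
\[
\Per(S)\le I(R)+\varepsilon,\qquad|S\cap\Omega_u|\ge V(r).
\]
Letting $r\uparrow R$ and $\varepsilon\downarrow0$, we obtain relatively compact
sets $S_i$ with $|\Omega_u\setminus S_i|\to0$ and $\limsup\Per(S_i)\le I(R)$. By
\eqref{eq:iso} and the strict monotonicity of $I$, also
$\limsup|S_i|\le V(R)=|\Omega_u|$. So $S_i\to\Omega_u$ in $L^1$. Lower
semicontinuity of the perimeter gives $\Per(\Omega_u)\le I(R)$, and \eqref{eq:iso}
gives the reverse inequality.

Finally, in the space form take $u(r)=\int_r^Rsp$ with $p=p_R$, extended by zero.
Its Hessian has the eigenvalues $-(sp)'$ and $-s'p$, the second with multiplicity
$n-1$. An integration by parts, using $s''=-\kappa s$, gives
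\[
\int_0^R\Big(\big((sp)'\big)^2+(n-1)(s'p)^2\Big)s^{n-1}
=\int_0^R\big(p'^2+\kappa p^2\big)s^{n+1}
=\big(\ell(R)+\kappa\big)\int_0^R(sp)^2s^{n-1}.
\]
This is equality in \eqref{eq:hess}.
\end{proof}

Property $(\mathrm I_0)$ is the sharp Euclidean isoperimetric inequality. It holds
on minimal submanifolds of Euclidean space of codimension at most two
\cite{Brendle}. It also holds on Cartan--Hadamard manifolds: by
Lemma~\ref{lem:bol} for $n=2$, by \cite{Kleiner,Croke} for $n=3,4$, and by the
recent preprint \cite{OpenAI} for all $n$. None of these references is used in
Section~\ref{sec:stokes}.

\begin{corollary}\label{cor:CH}
Let $M$ have property $(\mathrm I_0)$, as the manifolds just listed do. For every
open set $\Omega\subseteq M$ of finite positive volume and every
$u\in H^2_0(\Omega)$,
\[
\int_\Omega|\nabla^2u|^2\ge j_{n/2,1}^2\Big(\frac{\omega_n}{|\Omega|}\Big)^{2/n}
\int_\Omega|\nabla u|^2,
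\]
where $\omega_n$ is the volume of the unit ball of $\R^n$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:hess} to $u\in C_c^\infty(\Omega)$, use
$|\Omega_u|\le|\Omega|$, and pass to the closure.
\end{proof}

\begin{remark}
In $\R^n$ one has $\int|\nabla^2u|^2=\int(\Delta u)^2$. There
Corollary~\ref{cor:CH} is the buckling inequality of \cite{TZ,DSZ1,DSZ2}, and the
argument above is a short proof of it that is uniform in the dimension.
\end{remark}

\section{The First Stokes Eigenvalue}\label{sec:stokes}

Now let $n=2$. For an open set $\Omega\subseteq M$ define
\[
\mu_1(\Omega)=\inf\frac{2\int_\Omega|E(U)|^2}{\int_\Omega|U|^2},
\]
where $U\ne0$ ranges over the divergence-free fields in $H^1_0(\Omega)$ whose
extension by zero has compact support in $M$. This class contains all
divergence-free fields in $C_c^\infty(\Omega)$. If $\Omega$ is relatively compact,
the condition on the support is automatic and $\mu_1(\Omega)$ is the lowest
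eigenvalue of \eqref{eq:stokes}.

\begin{theorem}\label{thm:stokes}
Let $\kappa\ge0$, and let $M$ be a noncompact simply connected surface with
$K\le\kappa$ and $\kappa|M|\le2\pi$. Let $\Omega\subseteq M$ be a nonempty open set
of finite area, and let $B$ be the geodesic disk of constant curvature $\kappa$
with $|B|=|\Omega|$. Then
\begin{equation}\label{eq:FK}
\mu_1(\Omega)\ge\mu_1(B)=\ell(R),
\end{equation}
where $R$ is the radius of $B$. If $\Omega$ is relatively compact and equality
holds, then $\Omega$ agrees, up to a null set, with a domain isometric to $B$.
\end{theorem}

\begin{proof}
Let $U=J\nabla u$ be an admissible field, with $u$ from Lemma~\ref{lem:stream}. The
function $u$ need not vanish outside $\Omega$, but its gradient does. So
$|\Omega_u|=V(R_0)$ with $R_0\le R$. By \eqref{eq:energy}, the bound $K\le\kappa$,
Lemma~\ref{lem:bol} and Theorem~\ref{thm:hess},
\begin{equation}\label{eq:chain}
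2\int_M|E(U)|^2\ge\int_M\big(|\nabla^2u|^2-\kappa|\nabla u|^2\big)
\ge\ell(R_0)\int_M|U|^2\ge\ell(R)\int_M|U|^2 .
\end{equation}
Hence $\mu_1(\Omega)\ge\ell(R)$, and in particular $\mu_1(B)\ge\ell(R)$.

On $B$ the metric is $dr^2+s(r)^2d\theta^2$. A swirl $U=f(r)\,\partial_\theta$ is
divergence free, with $|U|^2=s^2f^2$ and $2|E(U)|^2=s^2f'^2$. Its Rayleigh quotient
is $\int_0^Rf'^2s^3\big/\int_0^Rf^2s^3$. The infimum of this quotient over smooth
even $f$ vanishing near $R$ is $\ell(R)$. Thus $\mu_1(B)=\ell(R)$.

Suppose that $\Omega$ is relatively compact and $\mu_1(\Omega)=\ell(R)$. Since
$|\nabla U|=|\nabla^2u|$ and $K$ is bounded on $\Omega$, identity
\eqref{eq:energy} shows that a minimizing sequence normalized in $L^2$ is bounded
in $H^1_0(\Omega)$. By Rellich's theorem there is a minimizer. For it, all
inequalities in \eqref{eq:chain} are equalities. The last one gives $R_0=R$, so
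$\Omega_u=\Omega$ up to a null set. The middle one gives $\Per(\Omega)=I(R)$ by
Theorem~\ref{thm:hess}. Lemma~\ref{lem:bol} completes the proof.
\end{proof}

\begin{corollary}\label{cor:nonpos}
On a simply connected surface with $K\le0$, every open set of finite positive area
satisfies $|\Omega|\,\mu_1(\Omega)\ge\pi j_{1,1}^2$. If $\Omega$ is relatively
compact and equality holds, then $\Omega$ is a flat disk up to a null set.
\end{corollary}

\begin{proof}
Take $\kappa=0$ in Theorem~\ref{thm:stokes}.
\end{proof}

\begin{remark}
If $\Omega$ is itself simply connected, we may take $M=\Omega$ in \eqref{eq:FK}.
The hypotheses then concern only $\Omega$, which may lie in an arbitrary surface.
\end{remark}

\begin{remark}
Two other viscous terms are in use on surfaces \cite{CCD}. For the Bochner
Laplacian the dissipation is $\int|\nabla U|^2=\int|\nabla^2u|^2$, and
Theorem~\ref{thm:stokes} holds with $\ell(R)+\kappa$ in place of $\ell(R)$, by the
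same proof. For the Hodge Laplacian the dissipation is
$\int(|\nabla^2u|^2+K|\nabla u|^2)$. An upper bound on $K$ then has the wrong sign,
and our argument gives no sharp comparison in variable curvature.
\end{remark}

\section{Examples}\label{sec:examples}

The scalar Faber--Krahn inequality needs nothing but the isoperimetric inequality.
For the Stokes operator, property $(\mathrm I_0)$ cannot replace simple
connectivity, even on a flat surface. Let $M=(-1,1)\times(\R/2\pi\mathbb Z)$, with
coordinates $(x,y)$, so that $|M|=4\pi$. Consider a smooth relatively compact
subset of $M$. If all its boundary curves are contractible, they bound flat disks,
and \eqref{eq:iso} holds as in Appendix~\ref{app:bol}. Otherwise at least two of
them wind around the cylinder, and the perimeter is at least
$4\pi=\sqrt{4\pi|M|}$. So $M$ has property $(\mathrm I_0)$. However, the shear
flows $f(x)\partial_y$ give $\mu_1(M)\le\pi^2/4$, whence
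\[
|M|\,\mu_1(M)\le\pi^3<\pi j_{1,1}^2 .
\]
For $f\ge0$ these flows have no compactly supported stream function.

When $\kappa>0$ and $\Omega$ has holes, it is not enough to bound the area of
$\Omega$ in place of that of $M$. For small $\varepsilon>0$, give $\R^2$ the metric
$dr^2+a(r)^2d\theta^2$, where $a$ is smooth and positive for $r>0$, with
\[
a=\sin r\ \text{ on }[0,\pi-2\varepsilon],\qquad
a=\varepsilon\ \text{ on }[\pi,\infty),\qquad a''\ge-a .
\]
This is a unit sphere with a thin tube attached, and $K\le1$. The part
$\Omega=\{\pi<r<\pi+\varepsilon^{-1/2}\}$ of the tube has area
$2\pi\sqrt\varepsilon$, while shear flows give $\mu_1(\Omega)\le\pi^2\varepsilon$.
Both quantities tend to zero with $\varepsilon$.

\begin{thebibliography}{99}

\bibitem{AL} M.~S. Ashbaugh and R.~S. Laugesen, \emph{Fundamental tones and
buckling loads of clamped plates}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 23
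(1996), 383--402.

\bibitem{Bandle} C.~Bandle, \emph{Isoperimetric Inequalities and Applications},
Pitman, 1980.

\bibitem{BS} C.~Bennett and R.~Sharpley, \emph{Interpolation of Operators},
Academic Press, 1988.

\bibitem{Bol} G.~Bol, \emph{Isoperimetrische Ungleichungen f\"ur Bereiche auf
Fl\"achen}, Jber. Deutsch. Math.-Verein. 51 (1941), 219--257.

\bibitem{Bossel} M.-H. Bossel, \emph{Membranes \'elastiquement li\'ees: extension
du th\'eor\`eme de Rayleigh--Faber--Krahn et de l'in\'egalit\'e de Cheeger},
C. R. Acad. Sci. Paris S\'er. I Math. 302 (1986), 47--50.

\bibitem{Brendle} S.~Brendle, \emph{The isoperimetric inequality for a minimal
submanifold in Euclidean space}, J. Amer. Math. Soc. 34 (2021), 595--603.

\bibitem{CCD} C.~H. Chan, M.~Czubak and M.~M. Disconzi, \emph{The formulation of
the Navier--Stokes equations on Riemannian manifolds}, J. Geom. Phys. 121 (2017),
335--346.

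\bibitem{Croke} C.~B. Croke, \emph{A sharp four dimensional isoperimetric
inequality}, Comment. Math. Helv. 59 (1984), 187--192.

\bibitem{DSZ1} G.~Dai, Y.~Sun and Y.~Zhang, \emph{The P\'olya--Szeg\H{o} buckling
conjecture in dimensions two through forty-seven}, arXiv:2611.15243.

\bibitem{DSZ2} G.~Dai, Y.~Sun and Y.~Zhang, \emph{The P\'olya--Szeg\H{o} buckling
conjecture in dimensions forty-eight and above}, arXiv:2612.19973.

\bibitem{Daners} D.~Daners, \emph{A Faber--Krahn inequality for Robin problems in
any space dimension}, Math. Ann. 335 (2006), 767--785.

\bibitem{HMP} A.~Henrot, I.~Mazari-Fouquer and Y.~Privat, \emph{Is the Faber--Krahn
inequality true for the Stokes operator?}, arXiv:2401.09801.

\bibitem{JOR} T.~Jankuhn, M.~A. Olshanskii and A.~Reusken, \emph{Incompressible
fluid problems on embedded surfaces: modeling and variational formulations},
Interfaces Free Bound. 20 (2018), 353--377.

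\bibitem{Kleiner} B.~Kleiner, \emph{An isoperimetric comparison theorem}, Invent.
Math. 108 (1992), 37--47.

\bibitem{Morgan} F.~Morgan, \emph{Regularity of isoperimetric hypersurfaces in
Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003), 5041--5052.

\bibitem{Mortazavi} H.~Mortazavi, \emph{Sharp Saint-Venant inequalities for clamped
plates under tension and compression}, arXiv:2612.50271.

\bibitem{NW} M.~Neilan and H.~Wan, \emph{A $C^0$ interior penalty method for the
stream function formulation of the surface Stokes problem}, arXiv preprint, 2024.

\bibitem{OpenAI} OpenAI, \emph{Generalized Cartan--Hadamard isoperimetry and
Euclidean equality rigidity}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{PS} G.~P\'olya and G.~Szeg\H{o}, \emph{Isoperimetric Inequalities in
Mathematical Physics}, Princeton University Press, 1951.

\bibitem{Ryff} J.~V. Ryff, \emph{Measure preserving transformations and
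rearrangements}, J. Math. Anal. Appl. 31 (1970), 449--458.

\bibitem{Scriven} L.~E. Scriven, \emph{Dynamics of a fluid interface. Equation of
motion for Newtonian surface fluids}, Chem. Eng. Sci. 12 (1960), 98--108.

\bibitem{Szego} G.~Szeg\H{o}, \emph{On membranes and plates}, Proc. Nat. Acad. Sci.
U.S.A. 36 (1950), 210--216.

\bibitem{TZ} Tang and Zhang, working preprint on the sharp planar
buckling--Dirichlet comparison, as described in \cite[Section~1]{DSZ1}.

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:bol}}\label{app:bol}

Put $\mathcal I(a)=\sqrt{4\pi a-\kappa a^2}$, so that $I(r)=\mathcal I(V(r))$ for
$n=2$. On the range $\kappa a\le2\pi$ this function is strictly increasing and
strictly concave, and $\mathcal I(0)=0$. Bol's inequality \cite{Bol,Bandle} states
that a smooth compact disk $D$ with $K\le\kappa$ and $\kappa|D|\le2\pi$ satisfies
$\Per(D)\ge\mathcal I(|D|)$, with equality only if $D$ is isometric to a geodesic
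disk of constant curvature $\kappa$.

Let $S\subset M$ be relatively compact with smooth boundary. Since $M$ is
diffeomorphic to $\R^2$, the outermost boundary curves of $S$ bound disjoint disks
$D_1,\dots,D_k$ that cover $S$. Their total area is at most $|M|$. Therefore
\[
\Per(S)\ge\sum_{i=1}^k\Per(D_i)\ge\sum_{i=1}^k\mathcal I(|D_i|)
\ge\mathcal I\Big(\sum_{i=1}^k|D_i|\Big)\ge\mathcal I(|S|).
\]
Equality throughout forces $k=1$, $S=D_1$ up to a null set, and equality in Bol's
inequality. Approximation by smooth sets extends \eqref{eq:iso} to all relatively
compact sets of finite perimeter.

If such a set gives equality in \eqref{eq:iso}, it minimizes the perimeter among
relatively compact sets of the same area. By the interior regularity theorem for
these minimizers \cite{Morgan}, it agrees up to a null set with a smoothly bounded
set, to which the preceding paragraph applies.\qed

\section{Proof of Lemma \ref{lem:mono}}\label{app:mono}

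The function $h$ is smooth and even. Substituting $q=\tau h$ and
$\tau'=1+\kappa\tau^2$ in \eqref{eq:riccati} gives
\begin{equation}\label{eq:h}
\tau h'=\ell(L)-(n+2)h+\tau^2h(h-\kappa).
\end{equation}
Write $h=h_0+h_2r^2+O(r^4)$. Comparing coefficients in \eqref{eq:h} and using
\eqref{eq:ell}, we find
\[
h_0=\frac{\ell(L)}{n+2}>\kappa,\qquad(n+4)h_2=h_0(h_0-\kappa)>0 .
\]
So $h'>0$ for small $r>0$. Suppose that $h'$ has a first zero $r_0\in(0,L)$. Then
$h(r_0)>h_0>\kappa$ and $h''(r_0)\le0$. Differentiating \eqref{eq:h} at $r_0$
gives
\[
\tau h''=2\tau\tau'\,h(h-\kappa)>0,
\]
a contradiction. Hence $h$ is positive and increasing. Since $\tau$ increases from
$\tau(0)=0$, the product $q=\tau h$ increases from $q(0)=0$.\qed

\end{document}
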